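\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\slim}{s-lim}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\am}{a_{\max}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Completeness for confining interactions]{Asymptotic completeness for $N$--body systems with confining interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and results}

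We prove asymptotic completeness for a class of $N$--body Schr\"odinger operators whose interactions grow with the distance. The simplest member of the class is the neutral Coulomb system in dimension $d=1$ or $d=2$,
\begin{equation}\label{coulomb}
H=\sum_j\frac{p_j^2}{2m_j}-\sum_{i<j}e_ie_j\,v(x_i-x_j),\qquad \sum_je_j=0,
\end{equation}
where $v(y)=|y|$ or $v(y)=\log|y|$, respectively. We show that every solution of the Schr\"odinger equation is asymptotically a superposition of states of freely moving, neutral, bound clusters. The same holds for the non-relativistic quark model with linear or harmonic confinement: every colourless state of $N$ quarks and antiquarks resolves into hadrons. The number of particles, the masses and the energy are arbitrary, and nothing is assumed about the spectra of subsystems.

These results are instances of one general theorem. Let
\[
X=\Big\{x\in\R^{dN}\Bigm| \sum m_jx_j=0\Big\},\qquad |x|^2=\sum m_j|x_j|^2,\qquad p=-i\nabla .
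\]
The letters $a,b,c$ denote partitions of $\{1,\dots,N\}$ into clusters, and $\am$ is the partition with one cluster. We write $b\le a$ if $b$ refines $a$, and $(ij)\le a$ if $i$ and $j$ lie in the same cluster of $a$. Put $X_a=\{x\mid x_i=x_j\text{ for }(ij)\le a\}$ and $X^a=X_a^\perp$, and split $x=x^a+x_a$ and $p=p^a+p_a$ accordingly.

Let $F$ be a finite dimensional Hilbert space with subspaces $F^a$ such that $F^{\am}=F$ and $F^b\subseteq F^a$ for $b\le a$. In the applications $F^a$ consists of the internal states in which all clusters of $a$ are neutral; it may be $\{0\}$. Given Hermitian operators $V^a(x^a)$ on $F^a$ we consider
\begin{align*}
H^a&=\tfrac12(p^a)^2+V^a&&\text{on }L^2(X^a;F^a),\\
H_a&=H^a+\tfrac12p_a^2&&\text{on }L^2(X;F^a).
\end{align*}
The full Hamiltonian is $H=H^{\am}$ on $\mathcal H=L^2(X;F)$. Let $P^a$ be the orthogonal projection of $\mathcal H$ onto $\mathcal H_{pp}(H^a)\otimes L^2(X_a)$. The set of thresholds and the wave operators are
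\[
\T=\bigcup_{a<\am}\sigma_{pp}(H^a),\qquad
\Omega_a^\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_a}P^a ,
\]
where $\sigma_{pp}$ is the set of eigenvalues. Partitions with $F^a=\{0\}$ do not contribute, and $\Omega^\pm_{\am}$ is the projection onto the bound states of $H$.

\begin{theorem}\label{thm:general}
Assume the conditions \emph{(H1)--(H4)} of Section~\ref{sec:cond}.
\begin{enumerate}
\item The set $\T$ is closed and countable. In $\R\setminus\T$ the eigenvalues of $H$ have finite multiplicity and no accumulation point.
\item The wave operators exist, and for either sign
\begin{equation}\label{ac}
\mathcal H=\bigoplus_a\Ran\Omega_a^\pm .
\end{equation}
\end{enumerate}
\end{theorem}

It follows that the scattering operator is unitary, that $H$ has no singular continuous spectrum, and that $\sigma_{ess}(H)=[\min\T,\infty)$. If $\T=\emptyset$ the spectrum is discrete.

Our main application is to pair interactions between abelian or non-abelian charges. Let $\mathfrak g$ be the Lie algebra of a compact group, with an invariant inner product. Particle $j$ carries a unitary representation of $\mathfrak g$ on a finite dimensional space $F_j$, which may include spin and flavour. Let $T_j=(T_j^\nu)_\nu$ be its Hermitian generators in an orthonormal basis. For a set $A$ of particles put $T_A=\sum_{j\in A}T_j$, and let
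\begin{equation}\label{model}
\begin{split}
F^a&=\big\{\phi\in F_1\otimes\dots\otimes F_N\mid T_A\phi=0\text{ for all }A\in a\big\},\\
V^a&=\sum_{i<j,\ (ij)\le a}\big(-T_i\cdot T_j\,v(x_i-x_j)+w_{ij}(x_i-x_j)\big).
\end{split}
\end{equation}
Here $w_{ij}(y)$ is Hermitian on $F_i\otimes F_j$, commutes with $T_i+T_j$ and is $C^1$ in $y\ne0$. For some $0\le\kappa<\min(2,d)$ and $\epsilon_0>0$ we require
\begin{equation}\label{short}
|w_{ij}(y)|+|y||\nabla w_{ij}(y)|\le C\begin{cases}|y|^{-\kappa},&|y|\le1,\\ |y|^{-1-\epsilon_0},&|y|\ge1.\end{cases}
\end{equation}
The function $v$ is real, even and smooth in $y\neq0$, and it obeys the bound \eqref{short} for $|y|\le1$. For $|y|\ge1$,
\begin{equation}\label{v}
v(y)=\sigma_0|y|^s+v_1(y),\qquad \partial^\alpha v_1=O(|y|^{-|\alpha|}),
\end{equation}
where $\sigma_0>0$ and $0\le s\le2$. For $s=0$ the power $|y|^s$ in \eqref{v} is to be read as $\log|y|$. The term $v_1$ may for instance be homogeneous of degree zero.

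\begin{theorem}\label{thm:pair}
The conclusions of Theorem~\ref{thm:general} hold for the model \eqref{model}--\eqref{v} in each of the following cases:
\begin{enumerate}
\item[(a)] $\mathfrak g$ is semisimple and $0\le s\le2$;
\item[(b)] $\mathfrak g$ is arbitrary and $0\le s<1$;
\item[(c)] $\mathfrak g$ is arbitrary and $s=d=1$.
\end{enumerate}
\end{theorem}

For $\mathfrak g=\R$ and $T_j=e_j$, cases (b) and (c) give the result for \eqref{coulomb}. For $\mathfrak g=su(3)$ and $d=3$, case (a) covers the quark model with the Cornell potential $v=\sigma_0|y|-\alpha_0|y|^{-1}$ and with the harmonic potential. The restriction $s\le2$ is optimal for a statement about all $N$; see Remarks~\ref{rem:final}. Although the intercluster potentials are unbounded, the wave operators need no long-range modification.

\begin{example}\label{ex:classical}
Let $v(y)=|y|^2$ and $w_{ij}=0$. In the classical model the $T_j$ are vectors in $\mathfrak g^*$ with sum zero, and the potential equals $|\sum T_j\otimes x_j|^2$. Take two quarks and two antiquarks with $T_1=T_2=-T_3=-T_4$. Every free motion with $x_1+x_2=x_3+x_4$ solves Hamilton's equations. So there is a classical channel in which four coloured particles separate. By Theorem~\ref{thm:pair} no quantum state corresponds to it. As the proof of Lemma~\ref{lem:coercive} shows, this is due to the non-commutativity of the charges.
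\end{example}

A second application is to string-flip, or flux tube, models. Give the particles charges in an abelian group, with sum zero. Call a set of particles neutral if its charges add up to zero. Let $\mathcal C$ be a family of neutral sets such that every neutral set is a disjoint union of members of $\mathcal C$. For $B\in\mathcal C$ let $\ell_B$ be a locally Lipschitz function of the relative positions in $B$, homogeneous of a common degree $s\ge1$ and positive unless the positions coincide. Let $F$ be any finite dimensional Hilbert space. If $a$ has a non-neutral cluster put $F^a=\{0\}$. Otherwise put $F^a=F$ and
\begin{equation}\label{flip}
V^a=\min_{c\le a,\ c\subseteq\mathcal C}\ \sum_{B\in c}\ell_B+\sum_{i<j,\ (ij)\le a}w_{ij}(x_i-x_j),
\end{equation}
with $w_{ij}$ Hermitian on $F$ and obeying \eqref{short}. Typically $\ell_B$ is the energy of a spring joining a pair, or the length of a shortest flux network joining $B$; cf.\ \cite{L,BC}.

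\begin{theorem}\label{thm:flip}
The conclusions of Theorem~\ref{thm:general} hold for the model \eqref{flip}.
\end{theorem}

The proof of Theorem~\ref{thm:pair} has three parts.

I) Separating a charged group of particles from the others by a distance $r$ costs potential energy at least of order $r^s$ (or $\log r$), uniformly in the configuration. See Lemma~\ref{lem:coercive}.

II) In a state of bounded energy, the amplitude of such a separation is much smaller than I) alone suggests. This is proved by induction over the partitions, with a multipole expansion along minimal spanning trees. It implies that the intercluster interaction is of short range \emph{between two energy cut-offs}. See Sections~\ref{sec:charge} and~\ref{sec:verify}.

III) This weak short-range property suffices for completeness. See Sections~\ref{sec:mourre}--\ref{sec:proof}.

\smallskip
When the potential does not decay, the basic problem of scattering theory is to find the channels which carry quantum states and to prove that there are no others. For one particle in a potential homogeneous of degree zero this problem was treated by Herbst \cite{H}, Herbst and Skibsted \cite{HS1,HS2}, and Hassell, Melrose and Vasy \cite{HMV}. The paper \cite{HS2}, which excludes the unstable classical channels, is the starting point of the present work. For many particles with interactions of degree zero, Georgescu and Nistor \cite{GN} determined the essential spectrum.

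For general $N$, completeness is due to Sigal and Soffer \cite{SS} for short-range pair potentials (see also \cite{Gr,S}), and to Derezi\'nski \cite{D} for decay $|y|^{-\mu}$ with $\mu>\sqrt3-1$. It can fail for slower decay \cite{Y}. We know of no earlier completeness theorem for the models above. In the physics literature Greenberg and Lipkin \cite{GL} discussed the semiboundedness of the quark model \eqref{model} and the van der Waals forces which it produces between hadrons. Part II) is a non-perturbative bound on these forces. Part III) adapts known methods: the induction of Froese and Herbst \cite{FH}, the convex function of Graf \cite{Gr}, the asymptotic velocity as in \cite{D,DG}, and the operators of Deift and Simon \cite{DS}.

Section~\ref{sec:cond} states the conditions and Section~\ref{sec:prelim} collects some tools. Theorem~\ref{thm:general} is proved in Sections~\ref{sec:mourre}--\ref{sec:proof}. The last two sections, which are independent of Sections~\ref{sec:mourre}--\ref{sec:proof}, verify the conditions for the two models.

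\section{Technical conditions and outline of proof}\label{sec:cond}

Inner products are linear in the second entry, and $\Pi_a$ is the orthogonal projection of $F$ onto $F^a$. The first two conditions concern regularity.

\begin{itemize}
\item[(H1)] $V^a=U^a+\sum_{i<j,\,(ij)\le a}w_{ij}(x_i-x_j)$. Here $w_{ij}(y)$ is Hermitian on $F$, leaves $F^a$ invariant whenever $(ij)\le a$, is $C^1$ in $y\ne0$ and obeys \eqref{short}.
\item[(H2)] $U^a$ is locally Lipschitz, and for some $C>0$ we have $U^a+C\ge0$ and $\pm x\cdot\nabla U^a\le C(U^a+C)$ almost everywhere on $X^a$.
\end{itemize}

The singularities in \eqref{short} are infinitesimally form bounded with respect to $p^2$. So $H^a$ is defined as a semibounded form sum, with form domain
\[
\Q^a=H^1(X^a;F^a)\cap\mathcal D\big((U^a+C)^{1/2}\big).
\]
The virial $K^a=(p^a)^2-x^a\cdot\nabla V^a$ is a bounded form on $\Q^a$. Fix $C_0$ such that $H^a+C_0\ge1$ for all $a$.

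The other two conditions concern a pair $b<a$. Put
\[
|x|^a_b=\min\big\{|x_i-x_j|\bigm|(ij)\le a,\ (ij)\not\le b\big\},\qquad I=\Pi_bV^a-V^b\Pi_b .
\]
Let $H^a_b=\frac12(p^a)^2+V^b$ on $L^2(X^a;F^b)$. Functions of this operator are extended by zero to $L^2(X^a;F^a)$. For $\lambda\in\R$ let
\begin{align*}
E&=1_{(-\infty,\lambda]}(H^a),&G&=(H^a+C_0)^{-1/2},\\
E_b&=1_{(-\infty,\lambda]}(H^a_b),&G_b&=(H^a_b+C_0)^{-1/2}.
\end{align*}
We assume that there is $\epsilon\in(0,1]$ such that for all $b<a$, $\lambda$ and $L$ the following bounds hold as $r\to\infty$. They are to be uniform in scalar Borel functions $\chi$ with $|\chi|\le1$ which vanish outside
\begin{equation}\label{region}
Y=\big\{x\in X^a\bigm| |x|^a_b\ge r,\ |x|\le Lr\big\}.
\end{equation}

\begin{itemize}
\item[(H3)] The operators $\chi(1-\Pi_b)E$, \ $G_b\chi IE$, \ $E_b\chi IG$ and $E_b\chi(x\cdot\nabla I)E_b$ have norm $O(r^{-\epsilon})$.
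\item[(H4)] The operators $E_b\chi IE$ and $E\chi(\xi\cdot\nabla V^a)E$, for fixed $\xi\in X^a\cap X_b$, have norm $O(r^{-1-\epsilon})$.
\end{itemize}

The conditions are inherited by each $H^a$, with $X^a$ and the partitions $b\le a$ in place of $X$ and all partitions. Our arguments never use that $\am$ has just one cluster. Hence whatever we prove for $H$ holds for every $H^a$, and we may argue by induction on $a$. We drop the superscript $\am$, and write $\Q_b$ for the form domain of $H_b$. Complex conjugation preserves the conditions, so it suffices to treat $t\to+\infty$.

\subsection{Outline of proof}
Consider two neutral clusters of bounded size at distance $r$ in the model \eqref{model}. Their interaction is of dipole--dipole type and of size $r^{s-2}$. This is not integrable for $s\ge1$, and it does not decay for $s=2$. For semisimple $\mathfrak g$, however, it maps the neutral sector into the charged one, where the energy is of order $r^s$. One therefore expects a charged amplitude of order $r^{-2}$ and an effective interaction of order $r^{s-4}$.

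The difficulty is that a cluster may consist of several hadrons and be as large as $r$. Its multipole moments are then small only because the state is screened on all smaller scales as well. This is the reason for the induction in Proposition~\ref{prop:screen}.

The resulting bounds require energy cut-offs next to the potential. Accordingly we use only observables of first order in $p$, whose commutators with $V$ are multiplication operators. When passing from $H$ to $H_b$ we insert a further cut-off between $p$ and $I$.

\section{Preliminaries}\label{sec:prelim}

For a function $J$ on $X$ we write $J_r=J(x/r)$. For $b<\am$ put $O_b=\{x\mid|x|_b>0\}$. These open sets cover $X\setminus\{0\}$.

\begin{lemma}\label{lem:comm}
Let $f\in C_0^\infty(\R)$, $J\in C_0^\infty(X)$ and $r\to\infty$. Then
\begin{equation}\label{c1}
\|G^{-1}[f(H),J_r]\|+\|G_b^{-1}[f(H_b),J_r]\|=O(r^{-1}).
\end{equation}
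If $\supp J\subset O_b$, then also
\begin{align}
\|G^{-1}(f(H)J_r-J_rf(H_b))E_b\|&=O(r^{-\epsilon}),\label{c2}\\
\|(f(H_b)J_r-J_rf(H))E\|&=O(r^{-\epsilon}).\label{c3}
\end{align}
\end{lemma}

\begin{proof}
By the Helffer--Sj\"ostrand formula it suffices to estimate resolvents, with polynomial loss in $|\operatorname{Im}z|^{-1}$. The bound \eqref{c1} holds since $[p^2,J_r]$ has norm $O(r^{-1})$ from $H^1$ to $L^2$. Next, $J_r$ maps $\Q_b$ into $\Q$, and $\Pi_bJ_r$ maps $\Q$ into $\Q_b$. Hence on $L^2(X;F^b)$
\begin{multline*}
J_r(H_b-z)^{-1}-(H-z)^{-1}J_r\\=(H-z)^{-1}\big(\tfrac12[p^2,J_r]+J_rI^*\big)(H_b-z)^{-1}.
\end{multline*}
The third bound of (H3) now gives \eqref{c2}. The adjoint identity and the first two bounds of (H3) give \eqref{c3}.
\end{proof}

\begin{lemma}\label{lem:field}
Let $Z\in C_0^\infty(X;X)$ satisfy $Z_i=Z_j$ on $\{x_i=x_j\}$ for all $i,j$, and let $D_Z=\re(Z\cdot p)$. As forms on $\mathcal D(H)$,
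\begin{equation}\label{field}
i[H,D_Z]=p\cdot(\re Z')p-\tfrac14\Delta\operatorname{div}Z-Z\cdot\nabla V,
\end{equation}
where $\re Z'$ is the symmetric part of the Jacobian. The same holds for $H_b$, with $V^b$ in place of $V$. Moreover, for all $\lambda\in\R$,
\begin{equation}\label{virial}
1_{\{\lambda\}}(H)\,K\,1_{\{\lambda\}}(H)=0.
\end{equation}
\end{lemma}

\begin{proof}
The group $e^{i\tau D_Z}$ is induced by the flow of $Z$ and is strongly continuous on $\Q$. Since $|Z_i-Z_j|\le C|x_i-x_j|$, the flow changes $|x_i-x_j|$ by a factor $e^{O(\tau)}$. By (H1) and (H2) the forms $\tau^{-1}(e^{-i\tau D_Z}He^{i\tau D_Z}-H)$ are therefore uniformly bounded on $\Q$ for small $\tau$. By dominated convergence they tend weakly to the right hand side of \eqref{field}. Evaluating them on $e^{-i\tau D_Z}\phi$ and $\psi$, with $\phi,\psi\in\mathcal D(H)$, gives \eqref{field}. For \eqref{virial} take $Z=J_r(x)x$ with $J=1$ near $0$, and let $r\to\infty$.
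\end{proof}

The next lemma will be used to verify (H3) and (H4), and does not rely on them.

\begin{lemma}\label{lem:loc}
Assume \emph{(H1)} and \emph{(H2)}. Let $P$ be an orthogonal projection in $F$, and let $\chi$ be a real bounded Lipschitz function with $P\chi\Q\subseteq\Q$. Suppose that $\ip u{Hu}\ge\Lambda\|u\|^2$ for $u\in P\chi\Q$, where $\Lambda>2\|HE\|$. Then
\[
\|P\chi E\|\le2\Lambda^{-1}\|\chi PV(1-P)E\|+\Lambda^{-1/2}\big\||\nabla\chi|PE\big\|.
\]
\end{lemma}

\begin{proof}
For $\psi\in\Ran E$ and $u=P\chi\psi$, testing $H\psi$ against $\chi u$ gives
\[
\ip u{Hu}=\re\ip u{P\chi H\psi-\chi PV(1-P)\psi}+\tfrac12\big\||\nabla\chi|P\psi\big\|^2 .
\]
Call the three norms in the assertion $n_0,n_1,n_2$. Taking the supremum over unit vectors $\psi$ we get $\Lambda n_0^2\le\|HE\|n_0^2+n_0n_1+\frac12n_2^2$. This implies the claim.
\end{proof}

We also need the following construction of Graf \cite{Gr}; see also \cite[Section~5.2]{DG}. Let $\pi_b$ be the orthogonal projection onto $X_b$.

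\begin{lemma}\label{lem:graf}
There are a smooth convex function $R$ on $X$, a number $\delta>0$ and functions $q_b\ge0$ with $\sum q_b=1$ such that
\begin{enumerate}
\item $\nabla R(x)-x$ is bounded;
\item $(\nabla R)_i=(\nabla R)_j$ where $|x_i-x_j|<\delta$;
\item $R''\ge\sum q_b\pi_b$, and $|x^b|\le1$ on $\supp q_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\rho>0$ let $R_0=\frac12\max_b(|x_b|^2+\rho^{\#b})$, where $\#b$ is the number of clusters. A maximizing $b$ obeys $|x^b|^2\le\rho^{\#b}$. If $(ij)\not\le b$, merging the clusters of $i$ and $j$ lowers $|x_b|^2$ by at most $C(|x^b|^2+|x_i-x_j|^2)$, and it raises $\rho^{\#b}$ to $\rho^{\#b-1}$. Hence $(ij)\le b$ for every maximizing $b$ if $|x_i-x_j|^2\le\rho^N$. Now convolve $R_0$, and the indicator functions of the regions where the various $b$ maximize, with a mollifier of small support.
\end{proof}

Let $\mathcal G$ be the space of real $g\in C_0^\infty(X)$ having property (2) for some $\delta>0$. For real $g_0\in C_0^\infty(X)$ the function $g_0(\eta\nabla R(x/\eta))$ belongs to $\mathcal G$, and its argument is $x+O(\eta)$. So for any open set $O$, the elements of $\mathcal G$ supported in $O$ span a uniformly dense subspace of $C_0(O)$. One of them equals $1$ near any given compact subset of $O$.

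\section{Mourre theory for $H$}\label{sec:mourre}

Put $\varrho(\lambda)=\min(1,\dist(\lambda,\T))$, and define $\tilde\varrho$ in the same way with $\T\cup\sigma_{pp}(H)$ in place of $\T$. Both functions are $1$--Lipschitz.

\begin{proposition}\label{prop:mourre}
Theorem~\ref{thm:general}~\emph{(1)} holds. Moreover, for all $\lambda\in\R$ and $\eta>0$ there is an open interval $\Delta\ni\lambda$ such that
\begin{equation}\label{mourre}
K\ge\tilde\varrho(\lambda)-\eta\quad\text{on }\Ran1_\Delta(H).
\end{equation}
\end{proposition}

\begin{proof}
This is clear if $X=\{0\}$. Assume it for all $H^b$ with $b<\am$. Then $\T=\bigcup_b(\T^b\cup\sigma_{pp}(H^b))$ is closed and countable. Fix $\lambda$ and $\eta$.

\emph{Step 1.} Cover the compact set $\sigma(H^b)\cap(-\infty,\lambda+1]$ by intervals of length less than $\eta$ as in \eqref{mourre}. We obtain $\beta\in(0,1)$ such that $K^b\ge\tilde\varrho^b(\mu)-2\eta$ on $\Ran1_{[\mu-\beta,\mu+\beta]}(H^b)$ for all $\mu\le\lambda$ and all $b<\am$. Diagonalize $p_b$ and note that
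\[
\xi^2+\tilde\varrho^b(\lambda-\xi^2/2)\ge\tilde\varrho^b(\lambda)\ge\varrho(\lambda).
\]
This gives
\begin{equation}\label{Kb}
K_b:=p_b^2+K^b\ge\varrho(\lambda)-2\eta\quad\text{on }\Ran1_{[\lambda-\beta,\lambda+\beta]}(H_b).
\end{equation}

\emph{Step 2.} Let $\Delta=(\lambda-\beta/2,\lambda+\beta/2)$. Pick $f\in C_0^\infty((\lambda-\beta,\lambda+\beta))$ equal to $1$ on $\Delta$, and $f_1\in C_0^\infty(\R)$ equal to $1$ on $\supp f$. Let $J,\tilde J\in C_0^\infty(O_b)$ be real, with $\tilde J=1$ on $\supp J$. For a unit vector $\psi\in\Ran1_\Delta(H)$ put $u=J_r\psi$ and $\tilde u=f(H_b)u$.

Let $\approx$ denote equality up to $O(r^{-\epsilon})$, uniformly in $\psi$. By \eqref{c3} we have $\tilde u\approx u$ in $\mathcal H$. By \eqref{c1} we have $\tilde J_r\tilde u\approx\tilde u$ in $\Q_b$. Using also \eqref{c2},
\[
u\approx f_1(H)u\approx f_1(H)\tilde J_r\tilde u\approx\tilde J_r\tilde u\quad\text{in }\Q .
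\]
Together with the last bound of (H3) this yields
\[
\ip u{Ku}\approx\ip{\tilde J_r\tilde u}{K\tilde J_r\tilde u}\approx\ip{\tilde J_r\tilde u}{K_b\tilde J_r\tilde u}\approx\ip{\tilde u}{K_b\tilde u}.
\]
So by \eqref{Kb}
\begin{equation}\label{piece}
\ip u{Ku}\ge(\varrho(\lambda)-2\eta)\|u\|^2-Cr^{-\epsilon}.
\end{equation}
The case $F^b=\{0\}$, in which $\tilde u=0$, is included.

Take a dyadic partition of unity
\[
1=J^0(x/2^{n_0})^2+\sum_{n\ge n_0}\sum_{b<\am}J^b(x/2^n)^2,
\]
with real $J^0\in C_0^\infty(X)$ and $J^b\in C_0^\infty(O_b)$, and apply the IMS formula to $K$. The localization error and the sum of the errors in \eqref{piece} are together less than $\eta$ if $n_0$ is large. For the central piece $u_0=J^0(x/2^{n_0})\psi$, the IMS formula for $H$ gives $\|u_0\|_\Q^2\le C\|1_{\{|x|\le C\}}\psi\|$. By Rellich's theorem the map $\psi\mapsto u_0$ is therefore compact into $\Q$. Hence there is a compact operator $M\ge0$ with
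\begin{equation}\label{compact}
K\ge\varrho(\lambda)-3\eta-M\quad\text{on }\Ran1_\Delta(H).
\end{equation}

\emph{Step 3.} If $\lambda\notin\T$ and $3\eta<\varrho(\lambda)$, then \eqref{compact} and \eqref{virial} exclude an infinite orthonormal family of eigenvectors with eigenvalues in $\Delta$. This proves Theorem~\ref{thm:general}~(1).

For general $\lambda$ let $P=1_{\{\lambda\}}(H)$. Pick a projection $P_0\le P$ of finite rank with $\|M(P-P_0)\|\le\eta$. By compactness we can shrink $\Delta$ so that $M(1_\Delta(H)-P)$ and $P_0K(1_\Delta(H)-P)$ have norm at most $\eta$. Since $P_0KP=0$, we get
\[
K\ge(\varrho(\lambda)-5\eta)(1-P_0)-2\eta\quad\text{on }\Ran1_\Delta(H).
\]
Either $P=0$ or $\tilde\varrho(\lambda)=0$. In both cases \eqref{mourre} follows with $7\eta$ in place of $\eta$.
\end{proof}

\section{The asymptotic velocity}\label{sec:velocity}

Let $\mathbf D=\frac d{dt}+i[H,\cdot]$ and $\zeta=p-x/t$. For $g\in\mathcal G$ and $t\ge1$ put
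\begin{equation}\label{Phi}
\Phi_g(t)=\mathbf D\big(tg(x/t)\big)=g(x/t)+\re\big(\nabla g(x/t)\cdot\zeta\big).
\end{equation}
The operators $\Phi_g(t)E$ are uniformly bounded. Below $g''$ is evaluated at $x/t$, and $|g''|$ is its absolute value as a symmetric matrix.

\begin{lemma}\label{lem:prop}
Let $g\in\mathcal G$ and $\lambda\in\R$. For $\phi,\psi\in\Ran E$,
\begin{gather}
\big|\ip\phi{(\mathbf D\Phi_g)\psi}-t^{-1}\ip{\zeta\phi}{g''\zeta\psi}\big|\le Ct^{-1-\epsilon}\|\phi\|\|\psi\|,\label{DPhi}\\
\int_1^\infty\big\||g''|^{1/2}\zeta e^{-itH}\psi\big\|^2\,\frac{dt}t\le C\|\psi\|^2.\label{smooth}
\end{gather}
The same holds with $H_b$ and $E_b$ in place of $H$ and $E$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:field},
\[
\mathbf D\Phi_g=t^{-1}\zeta\cdot g''\zeta-\tfrac14t^{-3}(\Delta^2g)(x/t)-\nabla g(x/t)\cdot\nabla V .
\]
Let $\delta$ be the constant in the definition of $g\in\mathcal G$. Divide $X$ into Borel sets according to the partition $c$ generated by the pairs with $|x_i-x_j|<\delta t$. On such a set $\nabla g(x/t)\in X_c$. So the last term vanishes if $c=\am$. Otherwise $|x|_c\ge\delta t$, and the second bound of (H4) applies with $r=\delta t$. This proves \eqref{DPhi}.

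For $H_b$ let $c'$ be the coarsest common refinement of $b$ and $c$. The $X^b$--component of $\nabla g(x/t)$ lies in $X_{c'}$, and it vanishes if $c'=b$. If $c'<b$ then $|x|^b_{c'}\ge\delta t$. Since $E_b\le1_{(-\infty,\lambda]}(H^b)$, we may apply (H4) to the pair $c'<b$ for each fixed $x_b$. The rest of the proof is the same for $H$ and $H_b$.

Let $\psi_t=e^{-itH}\psi$ with $\|\psi\|=1$. Pick $f\in C_0^\infty(\R)$ with $f(H)E=E$, and put $v_{\max}=\||p|f(H)\|$. For real $\chi\in C_0^\infty((v_{\max}+1,\infty))$ let $u=\chi(|x|/t)\psi_t$. By \eqref{c1}, $\|pu\|\le v_{\max}\|u\|+C/t$. So if $\Xi'=\chi^2$,
\begin{align*}
\frac d{dt}\ip{\psi_t}{\Xi(|x|/t)\psi_t}
&=t^{-1}\re\ip u{(|x|^{-1}x\cdot p-|x|/t)u}\\
&\le-t^{-1}\|u\|^2+Ct^{-2}.
\end{align*}
Thus $\int_1^\infty(\|u\|^2+\|pu\|^2)\,dt/t\le C$. It follows that for $v_{\max}+2\le L<L'$
\begin{equation}\label{large}
\int_1^\infty\|1_{\{L\le|x|/t\le L'\}}\zeta\psi_t\|^2\,\frac{dt}t\le C .
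\end{equation}

Choose $L$ so large that also $\supp g\subset\{|x|<L\}$. Let $R_\eta=\eta^2R(x/\eta)$, and take $g_1=\theta(R_\eta)\in\mathcal G$, with $\theta$ smooth and such that $g_1=R_\eta$ for $|x|\le L$. Integrating \eqref{DPhi} for $g_1$ and using \eqref{large}, we get
\[
\int_1^\infty\ip{\zeta\psi_t}{1_{\{|x|\le Lt\}}R_\eta''(x/t)\zeta\psi_t}\,\frac{dt}t\le C.
\]
For small $\eta$ we have $g''(y)=\pi_cg''(y)\pi_c$ whenever $|y^c|\le\eta$. Hence $|g''|\le CR_\eta''$ by Lemma~\ref{lem:graf}~(3), and \eqref{smooth} follows.
\end{proof}

\begin{proposition}\label{prop:velocity}
There is a spectral measure $\mathsf P$ on $X$, commuting with $H$, such that for all continuous $g$ vanishing at infinity
\begin{equation}\label{Gamma}
\slim_{t\to\infty}e^{itH}g(x/t)e^{-itH}=\Gamma(g):=\int g\,d\mathsf P .
\end{equation}
For $g\in\mathcal G$ and $f\in C_0^\infty(\R)$,
\begin{equation}\label{PhiGamma}
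\slim_{t\to\infty}e^{itH}f(H)\Phi_g(t)f(H)e^{-itH}=\Gamma(g)f(H)^2 .
\end{equation}
Moreover $\Ran\mathsf P(\{0\})=\mathcal H_{pp}(H)$.
\end{proposition}

\begin{proof}
The limit in \eqref{PhiGamma} exists by Lemma~\ref{lem:prop} and the Cauchy--Schwarz inequality. By \eqref{Phi}, replacing $\Phi_g(t)$ by $g(x/t)$ amounts to taking a Ces\`aro mean, up to $O(t^{-1})$. In view of \eqref{c1}, the limit in \eqref{Gamma} therefore exists for $g\in\mathcal G$ and commutes with $H$. By density it exists for all $g$, and it defines a $*$--homomorphism $\Gamma$ for which \eqref{PhiGamma} holds.

Let $J\in C_0^\infty(X)$ with $0\le J\le1$ and $J=1$ on the unit ball. For a unit vector $\psi\in\Ran E$ we have $|\frac d{dt}\ip{\psi_t}{J_r\psi_t}|\le C/r$. Integrating up to time $t$ and putting $r=Lt$ gives $\ip\psi{\Gamma(J_L)\psi}\ge1-C/L$. So $\Gamma$ is non-degenerate, and it is given by a spectral measure.

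Clearly eigenvectors lie in $\Ran\mathsf P(\{0\})$. Conversely let $\lambda\notin\T\cup\sigma_{pp}(H)$. By Proposition~\ref{prop:mourre} there is an open interval $\Delta\ni\lambda$ with $K\ge c_0>0$ on $\Ran1_\Delta(H)$. Let $\psi\in\Ran\mathsf P(\{0\})1_\Delta(H)$. For each $\eta>0$ we have $(1-J_{\eta t})\psi_t\to0$ in $\mathcal H$, and by \eqref{c1} also in $\Q$. For $Z=J_t(x)x$ this implies $\ip{\psi_t}{D_Z\psi_t}=o(t)$. On the other hand, by Lemma~\ref{lem:field} the forms $\mathbf DD_Z-K$ are uniformly bounded on $\Q$, and their coefficients vanish for $|x|<t$. Hence
\[
\frac d{dt}\ip{\psi_t}{D_Z\psi_t}\ge c_0\|\psi\|^2-o(1),
\]
and so $\psi=0$. Thus on $\Ran\mathsf P(\{0\})$ the spectral measure of $H$ is carried by a countable set.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:proof}

Let $b<\am$. Let $g\in\mathcal G$ be supported in $O_b$, let $J\in C_0^\infty(O_b)$ be real with $J=1$ near $\supp g$, and let $f\in C_0^\infty(\R)$ be real. We define $\Theta(t)=\Theta_1(t)\Theta_2(t)$, where
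\[
\Theta_1(t)=f(H_b)J_tf(H),\qquad\Theta_2(t)=f(H)\Phi_g(t)f(H).
\]

\begin{lemma}\label{lem:DS}
The operators $e^{itH_b}\Theta(t)e^{-itH}$ and their adjoints converge strongly as $t\to\infty$.
\end{lemma}

\begin{proof}
We compute
\[
\Theta_1'+i(H_b\Theta_1-\Theta_1H)=f(H_b)\big(t^{-1}\zeta\cdot(\nabla J)_t-iJ_tI\big)f(H)+O(t^{-2}).
\]
The term with $I$ is $O(t^{-1-\epsilon})$ by (H4). The term with $\nabla J$, multiplied on the right by $\Theta_2$, is $O(t^{-2})$ by \eqref{c1}, because $\nabla J$ vanishes on $\supp g$.

For the derivative of $\Theta_2$ we use \eqref{DPhi}. By \eqref{c2},
\[
f(H)\Theta_1^*=J_tf(H_b)^3+O(t^{-\epsilon})
\]
as operators into $\Q\subseteq H^1$, and $J=1$ near $\supp g$. So for unit vectors $\phi,\psi$, with $\phi_t=e^{-itH_b}\phi$ and $\psi_t=e^{-itH}\psi$,
\[
\frac d{dt}\ip{\phi_t}{\Theta\psi_t}=t^{-1}\ip{\zeta f(H_b)^3\phi_t}{g''\zeta f(H)\psi_t}+O(t^{-1-\epsilon}).
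\]
Now apply the Cauchy--Schwarz inequality and \eqref{smooth} for both $H$ and $H_b$. The integral of the right hand side over $[t_1,t_2]$ tends to zero as $t_1,t_2\to\infty$, uniformly in either vector when the other is fixed.
\end{proof}

In the rest of this section $\sim$ means that the difference tends to zero in $\mathcal H$ as $t\to\infty$.

\smallskip\noindent{\bf Existence and orthogonality}. Let $\phi=u\otimes\varphi$, where $u$ is an eigenvector of $H^b$ and $\hat\varphi\in C_0^\infty(X_b\cap O_b)$. Such vectors span a dense subspace of $\Ran P^b$. For $\phi_t=e^{-itH_b}\phi$ we have
\begin{equation}\label{free}
h(x/t)\phi_t\sim0
\end{equation}
whenever $h$ is bounded, continuous and zero on $\supp\hat\varphi$. Choose $g$ as above with $g=1$ near $\supp\hat\varphi$, and choose $f$ with $f(H_b)\phi=\phi$.

By \eqref{free} and \eqref{c2}, $\Theta_1^*\phi_t\sim f(H)\phi_t\sim\phi_t$. Also $f(H)(\Phi_g-1)\phi_t\sim0$ by \eqref{free}, since $f(H)p$ is bounded. Hence $\Theta^*\phi_t\sim\phi_t$, and Lemma~\ref{lem:DS} shows that $\Omega_b^+\phi$ exists.

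By \eqref{free} again, $\Ran\Omega_b^+\subseteq\Ran\mathsf P(X_b\cap O_b)$. The sets $X_b\cap O_b$ are mutually disjoint and do not contain $0$. So the ranges in \eqref{ac} are mutually orthogonal. They are closed, since $\Omega_b^+$ is isometric on $\Ran P^b$.

\smallskip\noindent{\bf Completeness}. The assertion is trivial if $X=\{0\}$, and we assume it for all $H^b$ with $b<\am$. Consider the vectors $\psi=\Gamma(g)\psi'$, where $\psi'$ has bounded energy and $g\in\mathcal G$ is supported in some $O_b$. By Proposition~\ref{prop:velocity} they span a dense subspace of $\mathcal H_{pp}(H)^\perp$.

Choose $f=1$ on the spectral support of $\psi'$. By \eqref{PhiGamma}, \eqref{c3} and \eqref{Gamma},
\[
\Theta e^{-itH}\psi'\sim\Theta_1e^{-itH}\psi\sim J_te^{-itH}\psi\sim e^{-itH}\psi .
\]
So Lemma~\ref{lem:DS} provides $\phi\in L^2(X;F^b)$ with $e^{-itH}\psi\sim e^{-itH_b}\phi$. Completeness for $H^b$, tensored with the free motion on $X_b$, gives vectors $\phi_c\in\Ran P^c$ such that
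\[
e^{-itH_b}\phi\sim\sum_{c\le b}e^{-itH_c}\phi_c .
\]
Therefore $\psi=\sum_c\Omega_c^+\phi_c$. This proves \eqref{ac}.\qed

\section{Localization of the charges}\label{sec:charge}

We turn to the model \eqref{model}, in one of the cases (a)--(c). We move a compactly supported part of $v$ into the $w_{ij}$, so that $v$ is smooth, and let $U^a$ be the sum of the terms containing $v$. Since $T_i\cdot T_j$ commutes with $T_i+T_j$, the operators $V^a$ act on $F^a$ and (H1) holds. Throughout this section $a$ is fixed. Put
\[
\omega(r)=\int_1^r\ell^{s-1}\,d\ell .
\]

\begin{lemma}\label{lem:coercive}
$U^a$ is bounded from below. There is $c_0>0$ such that for $b<a$ and $|x|^a_b\ge1$
\begin{equation}\label{coercive}
U^a(x)\ge c_0\,\omega(|x|^a_b)(1-\Pi_b)-C\quad\text{on }F^a .
\end{equation}
\end{lemma}

\begin{proof}
We decompose the potential into scales, in the spirit of \cite{FL}. Pick a radial $\vartheta\ge0$ in $C_0^\infty(\{|y|<1/2\})$ with $\int\vartheta^2=1$, and let $h=\vartheta*\vartheta$. For $\phi\in F^a$ and $\ell>0$ put
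\begin{align*}
S_\ell&=\sum_{A\in a}\sum_{i,j\in A}h\big((x_i-x_j)/\ell\big)\ip\phi{T_i\cdot T_j\phi}\\
&=\sum_{A\in a}\int\Big|\sum_{j\in A}\vartheta(y-x_j/\ell)T_j\phi\Big|^2dy\ \ge0 .
\end{align*}
Suppose $\ell\le|x|^a_b$. Then the functions $\sum_{j\in B}\vartheta(\cdot-x_j/\ell)T_j\phi$, for the clusters $B\in b$ contained in a given $A$, have disjoint supports. These supports have uniformly bounded volume, and the integrals of the functions are $T_B\phi\int\vartheta$. By the Cauchy--Schwarz inequality and finite dimensionality,
\begin{equation}\label{Sl}
|(1-\Pi_b)\phi|^2\le C\sum_{B\in b}|T_B\phi|^2\le C'S_\ell\qquad\text{for }\ell\le|x|^a_b .
\end{equation}

\emph{The case $s<2$.} By scaling, $v$ differs by a bounded function from a positive multiple of
\[
v_0(y)=\int_1^\infty\big(1-h(y/\ell)\big)\ell^{s-1}\,d\ell .
\]
Since $h(0)=1$ and $T_A\phi=0$, the potential built from $v_0$ has expectation $\frac12\int_1^\infty S_\ell\,\ell^{s-1}d\ell$ in $\phi$. Both assertions follow, using \eqref{Sl}.

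\emph{The case $s=2$.} Here $\mathfrak g$ is semisimple, and we may take $v=|y|^2$. Since $T_A\phi=0$,
\[
\ip\phi{U^a\phi}=\sum_{A\in a}\mathcal D_A^2,\qquad\mathcal D_A=\Big|\sum_{j\in A}x_j\otimes T_j\phi\Big| .
\]
Write $T_j(\xi)$, $\xi\in\mathfrak g_{\mathbf C}$, for the complexified representation; it is Hermitian for $\xi\in i\mathfrak g$. For $k\in\R^d$ let $\rho_k(\xi)=\sum_{j\in A}e^{ik\cdot x_j}T_j(\xi)$. We claim that, uniformly in $x$,
\begin{equation}\label{rho}
|\rho_k(\xi)\phi|\le C_\xi|k|\,\mathcal D_A .
\end{equation}
First let $\xi$ be a root vector, and choose $\xi_0\in i\mathfrak g$ with $[\xi_0,\xi]=\xi$. The Hermitian operator $W=\sum_{j\in A}(k\cdot x_j)T_j(\xi_0)$ satisfies $e^{iW}T_A(\xi)e^{-iW}=\rho_k(\xi)$. As $T_A(\xi)\phi=0$,
\[
|\rho_k(\xi)\phi|=|T_A(\xi)(e^{-iW}-1)\phi|\le C|W\phi|\le C|k|\,\mathcal D_A .
\]
Next, for any $\xi'$ we have
\[
\rho_k([\xi',\xi])\phi=[T_A(\xi'),\rho_k(\xi)]\phi=T_A(\xi')\rho_k(\xi)\phi .
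\]
The root vectors and their brackets span $\mathfrak g_{\mathbf C}$, so \eqref{rho} holds for all $\xi$.

Inserting the Fourier representation of $h$ in $S_\ell$ and using \eqref{rho}, we obtain $S_\ell\le C\ell^{-2}\ip\phi{U^a\phi}$. Now take $\ell=|x|^a_b$ in \eqref{Sl}.
\end{proof}

Since $y\cdot\nabla v-sv$ is bounded, the lemma implies (H2).

For the multipole expansion, fix $b<a$ and two clusters $B\ne B'$ of $b$ lying in the same cluster of $a$. Say that a real function $u$ has order $m$ if $\partial^\alpha u=O(|y|^{m-|\alpha|})$ for $|y|\ge1$ and $|\alpha|\le2$. For $m=0$ we also allow an added multiple of $\log|y|$. Put
\[
\mathcal I[u]=\sum_{i\in B,\,j\in B'}u(x_i-x_j)\,T_i\cdot T_j .
\]
We measure the charges inside the clusters of $b$ by the $x$--dependent norms
\[
[\phi]_\gamma=|\phi|+\sum_{c<b}(|x|^b_c)^\gamma\,|(1-\Pi_c)\phi|,\qquad\phi\in F^a .
\]

\begin{lemma}\label{lem:multipole}
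Let $u$ have order $m\le2$, let $0\le\gamma\le2$, and fix $L$. For $r\ge2$ and
\begin{equation}\label{tube}
|x|^a_b\ge r,\qquad|x^b|\le Lr,
\end{equation}
we have
\begin{align}
|\mathcal I[u]\Pi_b\phi|&\le Cr^{m-\gamma}[\phi]_\gamma,\label{m1}\\
|\ip{\Pi_b\phi'}{\mathcal I[u]\Pi_b\phi}|&\le Cr^{m-2}[\phi']_1[\phi]_1 .\label{m2}
\end{align}
If $\mathfrak g$ is semisimple then $\Pi_b\mathcal I[u]\Pi_b=0$. If $d=1$, $u=|y|$ and $\gamma\ge1$, the left hand side of \eqref{m2} is at most $Cr^{-\gamma}[\phi']_\gamma[\phi]_\gamma$.
\end{lemma}

\begin{proof}
Choose a rooted spanning tree of minimal length for the points $x_i$, $i\in B$. For an edge $e$, of length $\ell_e$, let $B_e\subset B$ be the part separated from the root by $e$. Let $c(e)<b$ be obtained by splitting $B$ into $B_e$ and $B\setminus B_e$. By minimality $\ell_e=|x|^b_{c(e)}$. Since $T_{B_e}$ vanishes on $F^{c(e)}\subseteq F^b$,
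\begin{equation}\label{flux}
|T_{B_e}\Pi_b\phi|\le C|(1-\Pi_{c(e)})\phi| .
\end{equation}
Do the same for $B'$, and write $u(x_i-x_j)$ as a telescoping sum along both trees. Operators belonging to $B$ commute with those belonging to $B'$, and $T_B\Pi_b=T_{B'}\Pi_b=0$. Hence
\begin{equation}\label{tree}
\mathcal I[u]\Pi_b=\sum_{e,e'}u_{ee'}\,T_{B_e}\cdot T_{B'_{e'}}\Pi_b,
\end{equation}
where $u_{ee'}$ is the mixed second difference of $u(y-y')$ along $e$ and $e'$.

These differences involve only values of $u$ in $\{|y|\ge r\}$, and they do not change if a constant is added to $u$. We may therefore replace $\log|y|$ by $\log(|y|/r)$ and cut $u$ off at scale $r$ near the origin. Then $|u''|\le Cr^{m-2}$ everywhere, so
\[
|u_{ee'}|\le Cr^{m-2}\ell_e\ell_{e'} .
\]
For \eqref{m1}, let the factor in \eqref{tree} with the longer edge act first, and use \eqref{flux} and $\ell_e,\ell_{e'}\le Cr$. For \eqref{m2}, let one factor act on each vector.

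If $d=1$ and $u=|y|$, then $|u_{ee'}|\le2\min(\ell_e,\ell_{e'})$, and $u_{ee'}=0$ unless $\max(\ell_e,\ell_{e'})\ge r/2$. Thus
\[
|u_{ee'}|\le Cr^{-\gamma}\min(\ell_e,\ell_{e'})\max(\ell_e,\ell_{e'})^\gamma,
\]
which gives the last assertion.

Finally let $\phi,\phi'\in F^b$, $i\in B$ and $j\in B'$. The functional $\xi\mapsto\ip{\phi'}{T_i(\xi)T_j^\nu\phi}$ vanishes on brackets, because $T_i([\xi,\xi'])=[T_B(\xi),T_i(\xi')]$ and $T_B$ annihilates both $\phi'$ and $T_j^\nu\phi$. For semisimple $\mathfrak g$ it is therefore zero.
\end{proof}

For $c<b$ we have $|x|^a_c=\min(|x|^b_c,|x|^a_b)$. Consequently
\begin{equation}\label{compare}
|x|^b_c\le C|x|^a_c\quad\text{in the region \eqref{tube}.}
\end{equation}

Lemma~\ref{lem:coercive} alone gives the following bound for $\gamma=s/2$. We shall need it for some $\gamma>\max(1,(1+s)/2)$.

\begin{proposition}\label{prop:screen}
Let $b<a$ and $0\le\gamma<\gamma_0:=\min(2,1+s+\epsilon_0)$. Then $(|x|^a_b)^\gamma(1-\Pi_b)E$ is bounded for every $\lambda$.
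\end{proposition}

\begin{proof}
We use induction on $b$, starting from the finest partition. So assume the assertion for all $c<b$. By dyadic summation it suffices to prove, for each $\gamma<\gamma_0$, that
\[
n(r):=\|1_{\{|x|^a_b\ge r\}}(1-\Pi_b)E\|=O(r^{-\gamma}).
\]

Fix $L$ large. If $|x|^a_b\ge r$ and $|x^b|>Lr$, then a minimal spanning tree of some cluster of $b$ has an edge of length at least $r$. So $|x|^a_c\ge r$ for some $c<b$. Since $1-\Pi_b\le1-\Pi_c$, the induction hypothesis shows that this region contributes $O(r^{-\gamma})$ to $n(r)$.

For the remaining region take a Lipschitz function $0\le\chi\le1$ which equals $1$ on the set \eqref{tube}, is supported in $\{|x|^a_b\ge r/2,\ |x^b|\le2Lr\}$, and has $|\nabla\chi|\le C/r$. We apply Lemma~\ref{lem:loc} to $H^a$ with $P=1-\Pi_b$. By \eqref{m1}, $\Pi_bU^a\Pi_b$ is bounded on $\supp\chi$. So $\Pi_b\chi$, and hence $P\chi$, preserves $\Q^a$. By \eqref{coercive} we can take $\Lambda=c_0\omega(r/2)-C$. This tends to infinity with $r$, and $\Lambda^{-1}=O(r^{-s})$.

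The interactions inside the clusters of $b$ commute with $\Pi_b$. The others are estimated by \eqref{short}, \eqref{m1}, \eqref{compare} and the induction hypothesis:
\[
\|\chi(1-\Pi_b)V^a\Pi_bE\|\le Cr^{s-\gamma}+Cr^{-1-\epsilon_0}\le C'r^{s-\gamma}.
\]
Altogether, for large $r$,
\[
n(r)\le Cr^{-\gamma}+Cr^{-1}n(r/2).
\]
Since $n\le1$ and $\gamma<2$, two applications of this inequality give $n(r)=O(r^{-\gamma})$.
\end{proof}

\section{Proof of Theorems~\ref{thm:pair} and~\ref{thm:flip}}\label{sec:verify}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
It remains to check (H3) and (H4). Fix $b<a$ and a number $\gamma$ with
\[
\max\big(1,(1+s)/2\big)<\gamma<\gamma_0 .
\]
Let $Y$ be the region \eqref{region}, and write $\Pi=\Pi_b$ and $\bar\Pi=1-\Pi_b$. By Proposition~\ref{prop:screen} and Lemma~\ref{lem:coercive},
\begin{equation}\label{e1}
\|1_Y\bar\Pi E\|\le Cr^{-\gamma},\qquad\|1_Y\bar\Pi G\|\le Cr^{-s/2}.
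\end{equation}
This contains the first bound of (H3).

Let $\mathcal I=\mathcal I[u]$ with $u$ of order $m\le2$. We combine \eqref{m1} and \eqref{compare} with Proposition~\ref{prop:screen} for $H^a$ and for $H^b$, and with Lemma~\ref{lem:coercive} for $H^b$. The result is
\begin{equation}\label{e2}
\|1_Y\mathcal I\Pi E\|+\|1_Y\mathcal IE_b\|\le Cr^{m-\gamma},\qquad\|1_Y\mathcal IG_b\|\le Cr^{m-s/2}.
\end{equation}

On $Y$ the contributions of the $w_{ij}$ to $I$, $x\cdot\nabla I$ and $\xi\cdot\nabla V^a$ are $O(r^{-1-\epsilon_0})$. Apart from these, the three operators are linear combinations of terms
\[
\Pi\,\mathcal I[v],\qquad\Pi\,\mathcal I[y\cdot\nabla v],\qquad\mathcal I[\partial_kv],
\]
respectively. The orders are $s$, $s$ and $s-1$. We split these terms into blocks with respect to $\Pi$ and $\bar\Pi$.

\emph{Blocks containing $\bar\Pi$.} By \eqref{e1} and the adjoints of \eqref{e2}, the block $\Pi\mathcal I[v]\bar\Pi$ contributes $O(r^{s-2\gamma})$ to $E_b\chi IE$. It contributes $O(r^{s/2-\gamma})$ to $G_b\chi IE$ and to $E_b\chi IG$. No block containing $\bar\Pi$ enters $E_b\chi(x\cdot\nabla I)E_b$. Since $\mathcal I[\partial_kv]=O(r^{s-1})$ on $Y$, its three blocks containing $\bar\Pi$ contribute $O(r^{s-1-2\gamma})$ to $E\chi(\xi\cdot\nabla V^a)E$. These bounds suffice, because $s-2\gamma<-1$.

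\emph{The blocks $\Pi\mathcal I\Pi$.} They vanish in case (a). In cases (b) and (c) we have $s\le1<\gamma$. By \eqref{e2} they contribute $O(r^{s-\gamma})$ to $G_b\chi IE$ and $E_b\chi IG$. By \eqref{m2} and Proposition~\ref{prop:screen} they contribute $O(r^{s-2})$ to $E_b\chi(x\cdot\nabla I)E_b$, and $O(r^{s-3})$ to $E\chi(\xi\cdot\nabla V^a)E$.

Their contribution to $E_b\chi IE$ is likewise $O(r^{s-2})$, which suffices in case (b). In case (c) we treat $v_1$ by \eqref{m2} and $|y|$ by the last assertion of Lemma~\ref{lem:multipole}, and obtain $O(r^{-\gamma})$. Thus (H3) and (H4) hold for some $\epsilon>0$, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flip}]
Let $U^a$ be the minimum in \eqref{flip}. It is non-negative, locally Lipschitz and homogeneous of degree $s$, so (H1) and (H2) hold. Each $\ell_B^{1/s}$ is globally Lipschitz, and hence so is $(U^a)^{1/s}$.

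Apply Lemma~\ref{lem:loc} with $P=1$ and with $\chi$ a cut-off function of $(U^a)^{1/s}/r$. For $n(r)=\|1_{\{U^a\ge r^s\}}E\|$ and large $r$ it gives $n(r)\le Cr^{-1}n(r/2)$. Therefore
\begin{equation}\label{rapid}
\|1_{\{U^a\ge r^s\}}E\|=O(r^{-\infty}).
\end{equation}
The same holds for $U^b$ and $E_b$.

There is $c_0>0$ such that $\ell_B\ge c_0r^s$ whenever $B$ has diameter at least $r/2$. On the open set where $|x|^a_b>r/2$ and $U^a<c_0r^s$, a minimizing partition in \eqref{flip} must therefore refine $b$.

If $b$ has a non-neutral cluster, this open set is empty, so $U^a\ge c_0r^s$ on $Y$. Otherwise $\Pi_b=1$, we have $U^b\ge U^a$ everywhere, and $U^a=U^b$ on the open set. So on $Y$ the function $U^a-U^b$ and its derivatives vanish almost everywhere outside $\{U^b\ge U^a\ge c_0r^s\}$. All these potentials and their gradients are $O(r^s)$ on $Y$. In both cases \eqref{rapid} shows that the operators in (H3) and (H4) are $O(r^{-\infty})$, apart from the contribution $O(r^{-1-\epsilon_0})$ of the $w_{ij}$.
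\end{proof}

\begin{remarks}\label{rem:final}\hfill
\begin{enumerate}
\item For $v=|y|^s$ with $s>2$, the quark Hamiltonian is unbounded from below for suitable $N$; cf.\ \cite{GL} for related instabilities. To see this, place $k$ quarks at each of two opposite unit vectors, and $2k$ antiquarks at the origin. Take the singlet in which all quarks are coupled symmetrically. If $\varpi$ is the highest weight of one quark, the potential energy is $(4-2^s)k^2|\varpi|^2+O(k)$. This is negative for large $k$, and dilations send it to $-\infty$.

\item For $s=2$ semisimplicity cannot be dropped. For three abelian charges $1,1,-2$ and $v=|y|^2$ we have $\T=\emptyset$. But the potential is $|\sum e_jx_j|^2$, and so the spectrum is purely continuous.

\item Permutations of identical particles commute with $H$ and permute the channels. So the theorems restrict to the fermionic and bosonic subspaces.

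\item We have not treated systems of non-zero total charge, additional long-range forces between the neutral clusters, or abelian charges with $1\le s<2$ outside case (c). In these situations one expects to need modified wave operators or further channels.
\end{enumerate}
\end{remarks}

\end{document}
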